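# A complex symmetric operator with no invariant subspace

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a bounded complex symmetric operator on separable Hilbert space with no nontrivial closed invariant subspace. The same operator is selfadjoint on a Krein space, so the Pontryagin–Krein–Phillips problem on invariant maximal semidefinite subspaces also has a negative answer. We further show that many operators in the norm closure studied by Garcia and Poore, including the Kakutani shift, are limits of complex symmetric operators without invariant subspaces.

## 1. Introduction

A *conjugation* is a conjugate-linear isometric involution. A bounded operator $T$ is *complex symmetric* if $T^*=CTC$ for some conjugation $C$, that is, if $T$ has a symmetric matrix in some orthonormal basis. Write $CSO$ for the set of these operators. Call $T$ *transitive* if its only closed invariant subspaces are $0$ and the whole space.

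### Previous results

Garcia and Poore [7] studied the norm closure $\overline{CSO}$. Guo, Ji and Zhu [8] proved their conjecture on weighted shifts, and Zhu [15] described the closure through approximate unitary equivalence. Invariant subspaces of complex symmetric operators have been obtained under additional spectral hypotheses, for example in [10].

In 2026, OpenAI [12] constructed a nonscalar operator without hyperinvariant subspaces, and Claude (Anthropic) [5] then constructed a transitive operator on Hilbert space. Proofs of the latter result appear in [3, 4]. Badea [3] obtained transitive operators that are real, quasinilpotent and quasidiagonal. These results provide neither complex symmetry nor selfadjointness for an indefinite inner product.

For indefinite inner products, the classical question is whether every bounded selfadjoint or unitary operator on a Krein space has an invariant maximal nonnegative subspace. The answer is positive:

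- when one index of the space is finite (Pontryagin [13]);
- when an off-diagonal corner of the operator is compact (Krein [11], Langer);
- for definitizable operators (Langer).

Phillips [14] raised the corresponding problem for commutative algebras. See [2] for this theory. To my knowledge, both this question and the invariant subspace problem for complex symmetric operators have remained open.

### New results

**Theorem A.** *On a separable infinite-dimensional complex Hilbert space there are a conjugation $\Gamma$, a selfadjoint unitary $J$ commuting with $\Gamma$, and a quasinilpotent transitive operator $T$ such that*
$$\Gamma T\Gamma=T,\qquad JTJ=T^*.$$
*In particular, $T$ is complex symmetric with respect to $C=J\Gamma$.*

**Corollary B.** *A separable Krein space carries a bounded selfadjoint operator and a unitary operator that are both transitive. Neither has an invariant maximal nonnegative or maximal nonpositive subspace.*

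**Theorem C.** *Let $S\in\overline{CSO}$, and suppose that the unital $C^*$-algebra $C^*(S)$ contains no nonzero compact operator. Then $S$ is a norm limit of transitive complex symmetric operators if and only if its spectrum is connected. Every irreducible unilateral weighted shift in $\overline{CSO}$ is such a limit.*

The proofs of Theorem A and Corollary B are self-contained.

### The method

We borrow two ideas from [5], as presented in [3, 4]. One is a limit of nilpotent matrices in which polynomials act almost independently on several copies of the preceding stage, together with the averaging argument of Lemma 5. The other is to encode commuting operators in a single operator by relations of the form $s^D=\eta y$.

Symmetry creates a new difficulty. We must exclude *null pairs*, that is, nonzero $v,w$ with $[f(T)v,w]=0$ for all polynomials $f$, where $[v,w]=\langle v,Cw\rangle$. A symmetric nilpotent matrix always has large invariant subspaces on which this form vanishes. Any two such subspaces give further null pairs $(v_1+v_2,v_1-v_2)$.

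We allow these pairs at every stage but prevent them from converging. We keep nine isotropic invariant subspaces, indexed by a $3\times3$ grid. A parity argument assigns a point of the grid, its label, to each relevant null pair. On passing to a copy of the preceding stage, the label is translated by an amount that depends on the copy. A limit of null pairs would therefore carry all nine labels, which is impossible.

## 2. Blocks and the grid lemma

All spaces, subspaces, forms, maps and bases that we construct are defined over $\mathbb R$ and then complexified. The vectors on which we test them are arbitrary complex vectors.

Let $K$ be a finite-dimensional space with a nondegenerate symmetric bilinear form $[\cdot,\cdot]$. Write $M^\circ$ for the annihilator of a subspace $M$. Call $M$ *isotropic* if $M\subset M^\circ$, and call an operator $A$ *symmetric* if $[Av,w]=[v,Aw]$.

An inner product is *adapted* if it has an orthonormal basis of real vectors $e_i,e_i'$ with
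$$[e_i,e_j']=\delta_{ij},\qquad [e_i,e_j]=[e_i',e_j']=0.$$
Then $[v,w]=\langle v,J\Gamma w\rangle$, where $\Gamma$ is complex conjugation and $J$ exchanges $e_i$ and $e_i'$. In particular, $|[v,w]|\le\|v\|\|w\|$. For pairs we use $\|(v,w)\|^2=\|v\|^2+\|w\|^2$, and linear maps act on both entries.

Let $G=(\mathbb Z/3)^2$, where $(i,j)$ lies in row $i$ and column $j$. Make $G$ a graph by declaring $\tau\sim\rho$ when $\tau$ and $\rho$ lie in different rows and in different columns. Translations preserve adjacency.

**Definition.** Let $q,m\ge1$ be integers, $d=2^{22}q$, and $R=\mathbb C[s]/(s^d)$. Put
$$U=\bigoplus_{\tau\in G}U_\tau,\qquad U_\tau=R^m,\qquad K=U\oplus U^\vee,$$
where $U^\vee$ is the linear dual of $U$. Give $K$ the form
$$[(u,f),(u',f')]=f(u')+f'(u).$$
A *block* is such a space $K$ together with any adapted inner product. The decompositions above need not be orthogonal. The *top* of a vector is its component in $U$.

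Let $t$ act as multiplication by $s$ on $U$ and as its transpose on $U^\vee$. Let $\mathcal E$ be the space of operators
$$(u,f)\mapsto(0,\beta(u,\cdot)),$$
where $\beta$ is a symmetric bilinear form on $U$ such that $\beta(su,u')=\beta(u,su')$, and $\beta(U_\tau,U_\rho)=0$ unless $\tau\sim\rho$. These operators commute with $t$, and the product of any two is zero. Thus
$$\mathcal I=t\mathbb C[t]+\mathcal E$$
is a commutative algebra of symmetric operators, and $A^{d+1}=0$ for all $A\in\mathcal I$.

The subspaces
$$N_\tau=U_\tau\oplus\bigoplus_{\rho\sim\tau}U_\rho^\vee,\qquad L_\sigma=U_\sigma\oplus\bigoplus_{\rho\ne\sigma}U_\rho^\vee$$
are invariant under $\mathcal I$, and
$$\sum_\tau N_\tau=K,\qquad [N_\tau,N_\rho]=0\ \text{ unless }\tau\sim\rho,\qquad N_\sigma\subset L_\sigma=L_\sigma^\circ. \tag{1}$$

For a pair $(v,w)$ with tops $a=(a_\tau)$ and $b=(b_\tau)$, put
$$\{\tau,\rho\}=a_\tau\otimes b_\rho+b_\tau\otimes a_\rho\in R^m\otimes_RR^m.$$
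To each point $\rho=(i,j)$ we attach three systems of relations:

- $(\mathrm{Row}_i)$: $a_\tau=0$ on row $i$, and $\{\tau,\tau'\}=0$ for distinct $\tau,\tau'$ in the same column.
- $(\mathrm{Col}_j)$: $a_\tau=0$ on column $j$, and $\{\tau,\tau'\}=0$ for distinct $\tau,\tau'$ in the same row.
- $(\mathrm{Sq}_{ij})$: $a_\tau=0$ on row $i$ and on column $j$.

Define the following closed subsets of $K\times K$.

- $Z$ consists of the pairs with $[Av,w]=0$ for all $A\in\mathcal I$.
- $Y$ consists of the pairs for which, for some $\sigma$, either all $a_\tau$ with $\tau\sim\sigma$ or all $b_\tau$ with $\tau\sim\sigma$ vanish modulo $s^q$.
- $X_\rho$ consists of the pairs satisfying one of the three systems attached to $\rho$ modulo $s^q$.
- $W_{\rho,\sigma}$ consists of the pairs which, for one of these three systems, satisfy *exactly* all relations not involving the index $\sigma$.

**Lemma 1 (grid lemma).**

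(a) $Z\subset Y\cup\bigcup_\rho X_\rho$.

(b) $Z\cap W_{\rho,\sigma}\subset Y\cup X_\rho$ for all $\rho,\sigma$.

(c) $\bigcap_\rho X_\rho\subset Y$.

*Proof.* Part (c) holds because $a_\rho$ vanishes modulo $s^q$ on $X_\rho$.

For (a) and (b), fix $(v,w)\in Z\setminus Y$. If $\tau\sim\rho$ and $\lambda$ is a linear functional on $R^m\otimes_RR^m$, then $(a,b)\mapsto\lambda(\{\tau,\rho\})$ is one of the forms defining $\mathcal E$. Hence
$$\{\tau,\rho\}=0\qquad\text{whenever }\tau\sim\rho. \tag{2}$$

*The support.* For a vector or tensor $x$ over $R$, let $\nu(x)\le d$ be its order of divisibility by $s$, with $\nu(0)=d$. Then
$$\nu(x\otimes y)=\min(d,\nu(x)+\nu(y)).$$
Choose $k\in\{q,2q,4q,\dots,2^{18}q\}$ so that none of the eighteen numbers $\nu(a_\tau),\nu(b_\tau)$ lies in $[k,2k)$. Note that $d\ge16k$. Put
$$\Sigma=\{\tau:\nu(a_\tau)<k\},\qquad \Sigma'=\{\tau:\nu(b_\tau)<k\}.$$

Since $(v,w)\notin Y$, every vertex has a neighbour in $\Sigma$ and one in $\Sigma'$. Given $\tau\in\Sigma$, choose a neighbour $\rho\in\Sigma'$. By (2), $\nu(b_\tau\otimes a_\rho)<2k$, so $\tau\in\Sigma'$ by the choice of $k$. By symmetry, $\Sigma=\Sigma'$. Outside $\Sigma$, both $a_\tau$ and $b_\tau$ vanish modulo $s^q$.

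*Parity.* Call $\tau_0,\dots,\tau_l\in\Sigma$ a *chain of length $l$* if $\{\tau_{i-1},\tau_i\}=0$ for each $i$. By (2), walks in the graph induced on $\Sigma$ are chains. We claim:

$(*)$ If a chain has odd length $l\le9$, then $\nu(\{\tau_0,\tau_l\})\ge2k$ and $\tau_0\ne\tau_l$.

Let $y_i$ be the tensor $a_{\tau_0}\otimes\dots\otimes a_{\tau_l}$ with the factor in position $i$ replaced by $b_{\tau_i}$. Then $y_{i-1}+y_i=0$, so $y_0+y_l=0$. Up to the order of the factors, this says
$$\{\tau_0,\tau_l\}\otimes a_{\tau_1}\otimes\dots\otimes a_{\tau_{l-1}}=0.$$
Thus $\nu(\{\tau_0,\tau_l\})\ge d-8k\ge2k$. On the other hand, $\nu(\{\tau,\tau\})<2k$ for $\tau\in\Sigma$, because $\alpha\otimes\beta+\beta\otimes\alpha\ne0$ for nonzero $\alpha,\beta\in\mathbb C^m$. This proves $(*)$.

*The shape of $\Sigma$.* By $(*)$, the graph on $\Sigma$ has no odd cycle, so $\Sigma$ is a union of two independent sets. Every independent set lies in a line, meaning a row or a column. The two lines cannot meet, since a common point would have no neighbour in $\Sigma$. Each line contains at least two points of $\Sigma$, since otherwise some point of the other line would have no neighbour in $\Sigma$.

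Two parallel lines induce a hexagon. So $\Sigma$ is either connected or a $2\times2$ square, whose only edges are its two diagonals.

*Proof of (a).* If $\Sigma$ is a square, some $(\mathrm{Sq}_{ij})$ holds modulo $s^q$. Suppose that $\Sigma$ is connected and lies in the two rows other than row $i$. Two points of $\Sigma$ in the same column are then joined by an odd path. By $(*)$, the system $(\mathrm{Row}_i)$ holds modulo $s^q$. The case of two columns is symmetric.

*Proof of (b).* Let $\rho=(i,j)$. Suppose first that the relations of $(\mathrm{Row}_i)$ not involving $\sigma$ hold exactly.

The set $\Sigma$ cannot be connected and contained in two columns. Indeed, one of those columns avoids $\sigma$ and contains two points $\tau,\tau'$ of $\Sigma$. They are joined by an even path, and the relation $\{\tau,\tau'\}=0$ closes this path to an odd chain, contrary to $(*)$.

Thus $\Sigma$ lies in two rows, with at least two points in each. Row $i$ contains at most the point $\sigma$ of $\Sigma$, so it is the missing row. If $\Sigma$ is connected, $(\mathrm{Row}_i)$ holds modulo $s^q$ as in (a). If $\Sigma$ is a square, one vertical side avoids $\sigma$ and so satisfies its relation exactly. This side and the two diagonals form a chain of length three joining the ends of the other vertical side. By $(*)$, $(\mathrm{Row}_i)$ again holds modulo $s^q$.

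The case of $(\mathrm{Col}_j)$ is symmetric.

Finally, suppose that the relations of $(\mathrm{Sq}_{ij})$ not involving $\sigma$ hold. Then row $i$ and column $j$ each contain at most one point of $\Sigma$. If $\Sigma$ is a square, it misses both, and $(\mathrm{Sq}_{ij})$ holds modulo $s^q$. If $\Sigma$ is connected, the argument for (a) gives $(\mathrm{Row}_i)$ or $(\mathrm{Col}_j)$. ∎

## 3. The inductive step

Let $\Omega=G\times G$, with elements $\omega=(g,\sigma)$, and let $\mathbb E$ denote the average over its $81$ points. For a block $K$, give $\widetilde K=K^\Omega$ the averaged inner product and the averaged bilinear form. This inner product is adapted. Put
$$\tilde t=\bigoplus_\omega t,\qquad \widetilde N_\tau=\bigoplus_{(g,\sigma)}N_{\tau+g},\qquad L=\bigoplus_{(g,\sigma)}L_\sigma.$$

When $\widetilde K$ is a subspace of a Hilbert space $K'$, let $V_\omega:K'\to K$ be the orthogonal projection onto $\widetilde K$ followed by evaluation at $\omega$. Then
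$$\mathbb E\|V_\omega v\|^2\le\|v\|^2,\qquad \|V_\omega\|\le9. \tag{3}$$

**Proposition 2.** *Given a block $K$ and $\varepsilon>0$, there is a block $K'$ containing $\widetilde K$, with its real structure, form and inner product, that has the following properties. Primes denote objects belonging to $K'$.*

(i) $\|t'-\tilde t\oplus0\|\le\varepsilon$.

(ii) *For any contractions $A_\omega\in\mathcal I$, some contraction in $t'\mathbb C[t']$ is within $\varepsilon$ of $(\bigoplus_\omega A_\omega)\oplus0$.*

(iii) *Every $y\in\widetilde N_\tau$ is within $\varepsilon\|y\|$ of $N'_\tau$.*

(iv) *If $p\in Y'$ and $\|p\|\le3$, then for some $\omega=(g,\sigma)$, one entry of $V_\omega p$ is within $\varepsilon$ of $N_\sigma^\circ$.*

(v) *If $p\in X'_\rho$ and $\|p\|\le3$, then for every $\omega=(g,\sigma)$, the pair $V_\omega p$ is within $\varepsilon$ of $W_{\rho+g,\sigma}$.*

*Proof.* **Step 1: a family of algebras.** Choose a real basis $x_1=\tilde t,x_2,\dots,x_r$ of the commutative algebra $\bigoplus_\omega\mathcal I$. Put $D=2^{22}(d+1)$. For $\eta\ge0$, let
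$$\mathcal B_\eta=\mathbb C[s_1,\dots,s_r]\big/\big(s_1^D-\eta s_2,\ \dots,\ s_{r-1}^D-\eta s_r,\ s_r^D\big).$$
The monomials with all exponents less than $D$ form a basis. We use it to identify all the $\mathcal B_\eta$ as vector spaces. The multiplication then depends polynomially on $\eta$.

For $\eta>0$, the monomial $s_1^{i_1}\cdots s_r^{i_r}$ is a nonzero multiple of $s_1^{i_1+Di_2+\dots+D^{r-1}i_r}$. Hence
$$\mathcal B_\eta=\mathbb C[s_1]/(s_1^{d'}),\qquad d'=D^r=2^{22}q',\qquad q'=(d+1)D^{r-1}.$$
The ideal $(s_1^{q'})$ is the span $I$ of the basis monomials with $i_r\ge d+1$. This subspace does not depend on $\eta$.

The spaces $\widetilde N_\tau$ have a common dimension $m'$. Put
$$U'_\tau=\mathcal B_\eta^{m'},\qquad U'=\bigoplus_\tau U'_\tau,\qquad K'=U'\oplus U'^\vee.$$
Let $S_j(\eta)$ be multiplication by $s_j$ on $U'$ and its transpose on $U'^\vee$. For $\eta>0$, any adapted inner product makes $K'$ a block with $t'=S_1(\eta)$, and every $S_j(\eta)$ belongs to $t'\mathbb C[t']$. The form, the subspaces $N'_\tau$ and the set $Y'$ do not depend on $\eta$. We will choose the inner product first and $\eta$ last.

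**Step 2: $\widetilde K$ as a subquotient at $\eta=0$.** Choose a basis $(y_{\tau,i})_i$ of each $\widetilde N_\tau$. Define $\pi:U'\to\widetilde K$ on $U'_\tau$ by
$$\pi(f_1,\dots,f_{m'})=\sum_i f_i(x_1,\dots,x_r)\,y_{\tau,i}.$$
Since $x_j^{d+1}=0$, this is a map of $\mathcal B_0$-modules, and it kills every vector with all entries in $I$. It maps $U'_\tau$ onto $\widetilde N_\tau$, so it is surjective by (1). Therefore the module map
$$\pi^\vee:\widetilde K\to U'^\vee,\qquad(\pi^\vee y)(u)=[y,\pi u],$$
is injective.

For $u\in U'$ and $\ell\in L$, put
$$e(u,\ell)=\big(u,\ \pi^\vee(\tfrac12\pi u+\ell)\big),\qquad \theta\, e(u,\ell)=\pi u+\ell.$$
The vectors $e(u,\ell)$ form a submodule $E\subset K'$, and $\theta:E\to\widetilde K$ is a surjective module map. Since $L$ is isotropic,
$$[e(u,\ell),e(u',\ell')]=[\pi u+\ell,\pi u'+\ell'].$$
Thus $\theta$ preserves the form, and $\ker\theta\subset E^\circ$. Both spaces have dimension $\dim U'-\frac12\dim\widetilde K$, so $\ker\theta=E^\circ$.

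**Step 3: the inner product.** Choose a complement of $E^\circ$ in $E$, and identify it with $\widetilde K$ through $\theta$. The operators $S_j(0)$ commute and are nilpotent. Hence $E^\circ$ has a basis $h_1,\dots,h_k$ with
$$S_j(0)h_i\in\operatorname{span}\{h_l:l>i\}\qquad\text{for all }i,j.$$
The annihilator of $\widetilde K$ in $K'$ is nondegenerate, of dimension $2k$. In it choose an isotropic complement of $E^\circ$, with basis $h_i'$ satisfying $[h_i,h_l']=\delta_{il}$.

Give $h_i$ degree $i$, the space $\widetilde K$ degree $0$, and $h_i'$ degree $-i$. Then $S_j(0)-x_j\oplus0$ strictly raises degree. On $E$, this follows from the choice of the $h_i$ and the fact that $\theta$ is a module map. For $h_i'$, note that the coefficient of $h_l'$ in $S_j(0)h_i'$ is $[h_i',S_j(0)h_l]$, which vanishes unless $l<i$.

For $\Lambda>1$, keep the inner product on $\widetilde K$, and declare the vectors $\Lambda^ih_i$, $\Lambda^{-i}h_i'$ to be an orthonormal basis of its orthogonal complement. This inner product is adapted. As $\Lambda\to\infty$,
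$$\|S_j(0)-x_j\oplus0\|=O(\Lambda^{-1}). \tag{4}$$

For $y\in\widetilde N_\tau$, choose $u\in U'_\tau$, linearly in $y$, with $\pi u=y$. By (1), $\pi^\vee y$ vanishes on $U'_\rho$ unless $\rho\sim\tau$. Hence $e(u,0)\in N'_\tau$. The difference $e(u,0)-y$ lies in $E^\circ$ and does not depend on $\Lambda$, so its norm is $O(\Lambda^{-1})\|y\|$. This gives (iii) for large $\Lambda$.

Extend $\pi$ to $K'$ by zero on $U'^\vee$, and let $\pi_\omega$ be its $\omega$-component. Write $v\in K'$ as $e+h'$, with $e\in E$ and $h'\in\operatorname{span}\{h_i'\}$. Then $V_\omega v=(\theta e)_\omega$. Define
$$\widehat V_\omega v=(\theta e+\pi h')_\omega.$$
The coefficients of $h'$ in the basis $(h_i')$ have modulus at most $\Lambda^{-1}\|v\|$. Also, $\theta e-\pi e\in L$. Therefore, for $\omega=(g,\sigma)$,
$$\|\widehat V_\omega-V_\omega\|=O(\Lambda^{-1}),\qquad \widehat V_\omega v\in\pi_\omega v+L_\sigma. \tag{5}$$

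Fix $\Lambda$ so large that (iii) holds, that $\|\widehat V_\omega-V_\omega\|\le\varepsilon/6$ for all $\omega$, and that (i) holds for $S_1(0)$ with error $\varepsilon/2$. By (4), we may also require that $\sum c_jS_j(0)$ be within $\varepsilon/4$ of $(\sum c_jx_j)\oplus0$ whenever $\sum c_jx_j$ is a contraction.

To prove (iv), let $v$ be an entry of $p$ whose top components at all $\tau\sim\sigma$ have entries in $I$. These components are killed by $\pi$. For $\omega=(0,\sigma)$, formulas (5) and (1) give
$$\widehat V_\omega v\in\sum_{\tau\not\sim\sigma}N_\tau+L_\sigma\subset N_\sigma^\circ.$$
This proves (iv).

**Step 4: the choice of $\eta$.** For all small $\eta>0$, (i) holds by continuity. Likewise, each $(\bigoplus A_\omega)\oplus0$ in (ii) is within $\varepsilon/2$ of some $\sum c_jS_j(\eta)$. Dividing this operator by $1+\varepsilon/2$ proves (ii).

Suppose that (v) fails along a sequence $\eta\to0$. Passing to a subsequence, we may assume that $\rho$, $\omega=(g,\sigma)$ and the system of relations are fixed, and that the offending pairs converge to a pair $p$. Its tops $a',b'$ satisfy that system in $\mathcal B_0$ modulo $I$.

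Each $x_j$ acts on the top of the $\omega$-th copy of $K$ as multiplication by an element of $sR$. This defines an algebra homomorphism $\chi:\mathcal B_0\to R$ that kills $I$. Let $a,b$ be the tops of $\widehat V_\omega p$. By (5) and the definition of $\pi$, there are $R$-linear maps $\Theta_\tau:R^{m'}\to R^m$ such that
$$a_{\tau+g}=\Theta_\tau\chi(a'_\tau),\qquad b_{\tau+g}=\Theta_\tau\chi(b'_\tau)\qquad\text{whenever }\tau+g\ne\sigma.$$
If neither $\tau+g$ nor $\tau'+g$ equals $\sigma$, it follows that
$$\{\tau+g,\tau'+g\}=(\Theta_\tau\otimes\Theta_{\tau'})\,\chi\big(a'_\tau\otimes b'_{\tau'}+b'_\tau\otimes a'_{\tau'}\big).$$
So all relations of the translated system that do not involve $\sigma$ hold exactly. That is, $\widehat V_\omega p\in W_{\rho+g,\sigma}$. Hence $V_\omega p$ is within $\varepsilon/2$ of this set, a contradiction. ∎

## 4. The operator

Start with any block $K_0$. We obtain $K_{n+1}$ from $K_n$ by Proposition 2, with an error $\varepsilon_n$ specified below. A subscript $n$ marks objects belonging to $K_n$.

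Let $B_n$ be the closed ball of radius $2$ in $K_n\times K_n$. Put
$$\varphi_n(v,w)=\max\{|[Av,w]|:A\in\mathcal I_n,\ \|A\|\le1\}.$$
Its zero set is $Z_n$. Define $\psi_n\le\varphi_n$ in the same way, using only $A\in t_n\mathbb C[t_n]$.

Let $\mathcal P_n$ be the compact set of polynomials $f$ with $f(0)=0$, $\deg f<d_n$ and $\|f(t_n)\|\le1$. By (1), there is $\kappa_n>0$ such that every $v\in K_n$ satisfies $|[v,x]|\ge\kappa_n\|v\|$ for some unit vector $x\in\bigcup_\tau N_{n,\tau}$.

Once $K_n$ is known, choose positive numbers $\delta_n,\gamma_n,\varepsilon_n$, in that order. We require each term of
$$1,\ \delta_0,\ \gamma_0,\ \varepsilon_0,\ \delta_1,\ \gamma_1,\ \varepsilon_1,\ \dots$$
to be at most $10^{-3}$ times its predecessor, and we impose three conditions.

**(P1)** If $p\in B_n$ is within $2\delta_n$ of every $X_{n,\rho}$, then it is within $2^{-n}$ of $Y_n$.

**(P2)** If $p\in B_n$ and $\varphi_n(p)\le\gamma_n$, then $p$ is within $\delta_n$ of $Y_n\cup\bigcup_\rho X_{n,\rho}$. If in addition $p$ is within $\gamma_n$ of $W_{n,\rho,\sigma}$, then it is within $\delta_n$ of $Y_n\cup X_{n,\rho}$.

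**(P3)** We have $\varepsilon_n\le\kappa_n/100$. Moreover, any Hilbert space operators $A,A'$ with $\|A\|\le\|t_n\|$ and $\|A'-A\|\le2\varepsilon_n$ satisfy
$$\|A'^{d_n}-A^{d_n}\|\le2^{-nd_n},\qquad \|f(A')-f(A)\|\le2^{-n}\quad(f\in\mathcal P_n).$$

Conditions (P1) and (P2) can be met by Lemma 1 and the compactness of $B_n$. Condition (P3) can be met because the polynomials involved have bounded degrees and coefficients.

Identify $K_n$ with the constant functions in $\widetilde K_n\subset K_{n+1}$. Then each $V_\omega:K_{n+1}\to K_n$ is the identity on $K_n$. Let $H$ be the completion of $\bigcup_nK_n$, and let $P_n$ be the orthogonal projection onto $K_n$. The maps $\Gamma$ and $J$ of the blocks are compatible and extend to $H$. They commute with each other and with every $P_n$, and $[v,w]=\langle v,J\Gamma w\rangle$ on $H$.

Extend an operator $A$ on $K_n$ to $K_{n+1}$ as $(\bigoplus_\omega A)\oplus0$, and iterate to obtain an operator $\widehat A$ on $H$. The map $A\mapsto\widehat A$ is an isometric nonunital $*$-homomorphism that preserves reality and symmetry. The space $K_n$ reduces $\widehat A$, and $\widehat A|_{K_n}=A$.

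By (i), the norm limit
$$T=\lim_n\widehat t_n$$
exists, and $\|T-\widehat t_n\|\le2\varepsilon_n$. It is real and symmetric, so $\Gamma T\Gamma=T$ and $JTJ=T^*$. By (P3), $\|T^{d_n}\|\le2^{-nd_n}$, so $T$ is quasinilpotent.

Applying (ii) to contractions $A_\omega$ that attain $\varphi_n(V_\omega p)$ with nonnegative pairing gives
$$\mathbb E\,\varphi_n(V_\omega p)\le\psi_{n+1}(p)+\varepsilon_n\|p\|^2\qquad(p\in K_{n+1}\times K_{n+1}). \tag{6}$$

Say that $p\in B_n$ *has label $\rho$ at level $n$* if $\varphi_n(p)\le\gamma_n$ and $\operatorname{dist}(p,X_{n,\rho})\le\delta_n$. A pair may have several labels.

**Lemma 3.** *Let $p$ have label $\rho$ at level $n+1$, and let $\omega=(g,\sigma)$. If $V_\omega p\in B_n$ and $\operatorname{dist}(V_\omega p,Y_n)>\delta_n$, then $V_\omega p$ has label $\rho+g$ at level $n$.*

*Proof.* By (6),
$$\varphi_n(V_\omega p)\le81(\gamma_{n+1}+4\varepsilon_n)\le\gamma_n.$$
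Apply (v) to a point of $X_{n+1,\rho}$ nearest to $p$, which has norm at most $3$. With (3), this gives
$$\operatorname{dist}(V_\omega p,W_{n,\rho+g,\sigma})\le9\delta_{n+1}+\varepsilon_n\le\gamma_n.$$
Now use (P2). ∎

## 5. Transitivity

Suppose that $T$ has a nontrivial closed invariant subspace $M$. Choose nonzero $\xi\in M$ and nonzero $\zeta$ with $J\Gamma\zeta\perp M$. Then
$$[f(T)\xi,\zeta]=0\qquad\text{for every polynomial }f. \tag{7}$$
Normalize $p_\infty=(\xi,\zeta)$ to have norm $1$. Put $\Delta_n=\|p_\infty-P_np_\infty\|$, so that $\Delta_n\to0$.

**Lemma 4.** *There is $c\in(0,1]$ such that $\operatorname{dist}(p_\infty,Y_k)\ge c$ for all large $k$.*

*Proof.* Choose $n$ with $\|P_n\xi\|\ge\|\xi\|/2$. There is a unit vector $x$ in some $N_{n,\tau_0}$ with $|[\xi,x]|\ge\kappa_n\|\xi\|/2$.

Put $x_{n,\tau_0}=x$, and $x_{n,\tau}=0$ for $\tau\ne\tau_0$. Recursively, let $x_{k+1,\tau}\in\widetilde K_k$ have component $x_{k,\tau+g}$ at $(g,\sigma)$. By induction,
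$$\|x_{k,\tau}\|\le1,\qquad\sum_\tau x_{k,\tau}=x,\qquad P_kx_{k+1,\tau}=x/9.$$
Property (iii), applied to the orthogonal projection of $x_{k+1,\tau}$ onto $\widetilde N_{k,\tau}$, shows that $\max_\tau\operatorname{dist}(x_{k,\tau},N_{k,\tau})$ increases by at most $\varepsilon_k$ at step $k$. So it never exceeds $2\varepsilon_n$.

For $k>n$, the orthogonal projection $y$ of $x_{k,\tau}$ onto $N_{k,\tau}$ therefore satisfies $\|y\|\le1$ and
$$|[\xi,y]|\ge\Big(\frac{\kappa_n}{18}-2\varepsilon_n\Big)\|\xi\|-\Delta_{k-1}.$$
The first term is positive by (P3). The same argument applies to $\zeta$. Hence there is $c_0>0$ such that, for all large $k$ and every $\tau$, both $\xi$ and $\zeta$ are at distance at least $c_0$ from $N_{k,\tau}^\circ$.

Let $p\in Y_{k+1}$ with $\|p-p_\infty\|\le1$. For the $\omega$ supplied by (iv),
$$c_0-\varepsilon_k\le\|V_\omega p-p_\infty\|\le9\|p-P_kp_\infty\|+\Delta_k\le9\|p-p_\infty\|+10\Delta_k.$$
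We may take $c=\min(1,c_0/10)$. ∎

**Lemma 5.** *There are pairs $p_N\in K_N\times K_N$ with $\varphi_N(p_N)\le\gamma_N$ and $p_N\to p_\infty$.*

*Proof.* For $f\in\mathcal P_k$, (7) and (P3) give $|[f(\widehat t_k)\xi,\zeta]|\le2^{-k}$. Since $K_k$ reduces the contraction $f(\widehat t_k)$,
$$\psi_k(P_kp_\infty)\le2^{-k}+\Delta_k^2.$$

Fix $N$. For $k>N$, choose $\omega_N,\dots,\omega_{k-1}$ independently and uniformly in $\Omega$, and put
$$p=V_{\omega_N}\cdots V_{\omega_{k-1}}P_kp_\infty\in K_N\times K_N.$$
Iterating (3) and (6) gives
$$\mathbb E\|p-P_Np_\infty\|^2\le\Delta_N^2,\qquad \mathbb E\,\varphi_N(p)\le2^{-k}+\Delta_k^2+2\varepsilon_N.$$
For large $k$, the last bound is at most $\gamma_N/3$. By Markov's inequality, some outcome $p_N$ satisfies both $\varphi_N(p_N)\le\gamma_N$ and $\|p_N-P_Np_\infty\|\le2\Delta_N$. ∎

*Proof of Theorem A.* Fix $n$ so large that $\Delta_n<c/10$, that $2^{-n}<c/10$, and that Lemma 4 applies to all $k\ge n$.

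For large $N>n$, the pair $p_{N+1}$ is within $c/2$ of $p_\infty$. By (P2) and Lemma 4, it has some label $\rho$ at level $N+1$. Put
$$y_N=P_Np_\infty,\qquad y_N^g=V_{(g,0)}p_{N+1}\quad(g\in G).$$
By (3), $\|y_N^g-y_N\|\le9\|p_{N+1}-P_Np_\infty\|$, which tends to zero. Fix $N$ so large that
$$\sum_g\|y_N^g-y_N\|^2\le\delta_n^2/2.$$

We now move all ten pairs down to level $n$, using the same map $V_\omega$ for all of them at each step. Denote the pairs at level $k$ by $y_k$ and $y_k^g$, and put
$$\Phi_k=\frac{25}{c^2}\|y_k-P_np_\infty\|^2+\frac1{\delta_n^2}\sum_g\|y_k^g-y_k\|^2.$$
We have $\Phi_N\le1$. Every $V_\omega$ used fixes $P_np_\infty$. So (3) allows us to choose $\omega$ at each step so that $\Phi_k\le\Phi_{k+1}$.

For $n\le k\le N$, all ten pairs are consequently within
$$\delta_n+c/5+\Delta_n<c/2$$
of $p_\infty$. They lie in $B_k$, and their distance from $Y_k$ exceeds $c/2>\delta_k$.

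Lemma 3 therefore applies at every step, starting with the step from $N+1$ to $N$. It shows that $y_n^g$ has label $\rho+g+h$ at level $n$, where $h$ is the sum of the translations used below level $N$. In particular, $h$ does not depend on $g$.

As $g$ ranges over $G$, so does $\rho+g+h$. Since $\|y_n^g-y_n\|\le\delta_n$, the pair $y_n$ is within $2\delta_n$ of all nine sets $X_{n,\rho'}$. By (P1), it is within $2^{-n}<c/10$ of $Y_n$. This contradicts $\operatorname{dist}(y_n,Y_n)>c/2$. Hence $T$ is transitive. ∎

*Proof of Corollary B.* Give $H$ the indefinite inner product $\langle Jv,w\rangle$. Both eigenspaces of $J$ are infinite-dimensional. In this Krein space, $T$ is selfadjoint and $e^{iT}$ is unitary.

Since $e^{iT}-I$ is quasinilpotent, the logarithmic series expresses $T$ as a norm limit of polynomials in $e^{iT}$. Thus $e^{iT}$ is also transitive. Maximal semidefinite subspaces are closed, nonzero and proper, so none is invariant under either operator. ∎

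## 6. The norm closure

Let $\mathcal N$ be the norm closure of the nilpotent operators. Write $\sim_a$ for approximate unitary equivalence and $A^{\mathsf T}$ for the transpose. We use three classical results.

1. **Apostol–Foiaş–Voiculescu** [1; 9, Ch. 5]. An operator $A$ lies in $\mathcal N$ if and only if its spectrum and essential spectrum are connected and contain $0$, and $A-\lambda$ has index zero whenever it is semi-Fredholm.
2. **Apostol, Herrero** [9, Ch. 8]. If $Q$ is quasinilpotent and no power of $Q$ is compact, then the closure of its similarity orbit is $\mathcal N$.
3. **Voiculescu** [6, §II.5]. If $C^*(S)$ contains no nonzero compact operator, then $S\sim_aS\oplus S$. If $S\sim_aS'$ are both irreducible and $C^*(S)$ contains a nonzero compact operator, then $S$ and $S'$ are unitarily equivalent.

*Proof of Theorem C.* Transitive operators have connected spectrum, and the operators with disconnected spectrum form an open set. This proves necessity.

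For sufficiency, fix the conjugation $C(x,y)=(\bar y,\bar x)$ on $\ell^2\oplus\ell^2$. Let $\mathcal S$ be the set of operators $A$ for which $A\oplus A^{\mathsf T}$ is a norm limit of transitive $C$-symmetric operators. This set is closed. It is also invariant under similarity, because $F\oplus(F^{\mathsf T})^{-1}$ preserves the bilinear form for every invertible $F$. We claim that $\mathcal N\subset\mathcal S$.

Let $\mathsf J_d$ be the nilpotent Jordan cell of size $d$. Start Section 4 with a block $K_0$ in which the monomial basis and its dual together form an orthonormal basis. Then
$$H=H_1\oplus J\Gamma H_1\oplus H_0,$$
where $\widehat t_0$ acts as the infinite direct sum $\mathsf J_d^{(\infty)}$ on $H_1$, as its transpose on $J\Gamma H_1$, and as zero on $H_0$. The space $H_0$ is infinite-dimensional and invariant under $J\Gamma$, so it splits as $H_2\oplus J\Gamma H_2$. Since $\varepsilon_0$ can be arbitrarily small,
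$$\mathsf J_d^{(\infty)}\oplus0^{(\infty)}\in\mathcal S\qquad\text{for every }d\in2^{22}\mathbb N.$$

Every nilpotent $d\times d$ matrix is a limit of matrices similar to $\mathsf J_d$. Hence $\mathcal S$ contains $B^{(\infty)}\oplus0^{(\infty)}$ for every nilpotent matrix $B$. By truncation, it contains
$$Q=\bigoplus_{k\ge1}(k^{-1}\mathsf J_k)^{(\infty)}.$$
This operator is quasinilpotent and has no compact power, so result 2 proves the claim.

Now let $S$ satisfy the hypotheses and have connected spectrum. After a translation, assume that $0$ is in its spectrum. As observed in [7], there are conjugations $C_n$ with $C_nS^*C_n\to S$. Thus $S\sim_aS^{\mathsf T}$, and every semi-Fredholm index of $S-\lambda$ equals its own negative and so is zero. The spectrum and essential spectrum of $S$ agree, because the Calkin map is injective on $C^*(S)$.

Result 1 gives $S\in\mathcal N\subset\mathcal S$, and result 3 gives $S\sim_aS\oplus S^{\mathsf T}$. Therefore $S$ is a norm limit of transitive complex symmetric operators.

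Finally, let $S\in\overline{CSO}$ be an irreducible unilateral weighted shift. It is injective and $S^{\mathsf T}$ is not, so they are not unitarily equivalent. By result 3, $C^*(S)$ contains no nonzero compact operator. The spectrum of $S$ is a closed disc, possibly a single point, so the first part applies. ∎
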